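\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\detp}{\operatorname{det}_{+}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Exc}{Exc}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\title[A birational Miyaoka--Yau inequality]{A birational Miyaoka--Yau inequality and uniformization by symmetric differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

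\begin{abstract}
We show that, for a given canonical volume, no variety has asymptotically more symmetric differentials than a ball quotient. More precisely, every complex projective manifold $X$ of dimension $n\geq 2$ with a simple normal crossing divisor $D$ satisfies
\[
\vol(\Omega_X(\log D))\leq \binom{2n}{n}\frac{\vol(K_X+D)}{(n+1)^n}.
\]
No minimality or positivity is assumed, and a twisted form of the inequality contains the classical Miyaoka--Yau inequality as a limit.

We also study the equality case. A projective manifold of general type attains equality if and only if it is birational to a smooth compact ball quotient. For a pair of log general type, equality forces the log-canonical model to be the Baily--Borel--Mok compactification of a ball quotient, with no assumption on the singularities of this model.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 2$, and let $\Gamma\subset\PU(n,1)$ be a lattice, possibly with torsion. Adding finitely many points to $\B^n/\Gamma$ gives a normal projective variety, its Baily--Borel--Mok compactification \cite{BB66,Mok12}. If $\Gamma$ contains no complex reflection, this variety is log-canonical and has ample canonical divisor. The usual way to recognize ball quotients is through the equality case in the Miyaoka--Yau inequality \cite{Miy77,Yau77}
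\begin{equation}\label{eq:MY}
\big(2(n+1)c_2(X)-nc_1^2(X)\big)\cdot K_X^{n-2}\geq 0 .
\end{equation}
This inequality is attached to a particular model, and its equality case is sensitive to the singularities. Cadorel \cite{Cad24} obtained a uniformization theorem for a class of isolated log-canonical singularities, and showed by examples that equality in \eqref{eq:MY} does not suffice for worse ones.

\medskip
The goal of this article is to give an inequality, and a uniformization criterion, that involve only birational invariants. Let $(X,D)$ be a \emph{log pair}: $X$ is a connected complex projective manifold of dimension $n\geq2$, and $D$ is a reduced, possibly empty, simple normal crossing divisor. We will compare the two numbers
\begin{align*}
\vol(K_X+D)&=\limsup_{m\to\infty}\frac{h^0(X,m(K_X+D))}{m^n/n!},\\
\vol(\Omega_X(\log D))&=\limsup_{m\to\infty}\frac{h^0(X,\Sym^m\Omega_X(\log D))}{m^{2n-1}/(2n-1)!}.
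\end{align*}
They depend only on $X\setminus D$. It is useful to allow a twist by the log-canonical divisor (see Section~\ref{sec:volumes}). For $t\in\Q_{\geq0}$, we put
\[
v_t(X,D)=\vol\Big(\Omega_X(\log D)\big\langle\tfrac{t}{n+1}(K_X+D)\big\rangle\Big),
\qquad
b(t)=\binom{2n-1}{n}\frac{(t+2)(t+1)^{n-1}}{(n+1)^n}.
\]

\begin{thm}\label{thm:ineq}
Every log pair $(X,D)$ satisfies
\begin{equation}\label{eq:main}
\vol(\Omega_X(\log D))\leq\binom{2n}{n}\frac{\vol(K_X+D)}{(n+1)^n}.
\end{equation}
If $K_X+D$ is big, then for all $t\in\Q_{\geq 0}$,
\begin{equation}\label{eq:twisted}
v_t(X,D)\leq b(t)\,\vol(K_X+D).
\end{equation}
\end{thm}

Inequality \eqref{eq:main} is the case $t=0$ of \eqref{eq:twisted}. On a minimal surface of general type it reads $\vol(\Omega_X)\leq\frac23c_1^2$. Since $\vol(\Omega_X)\geq c_1^2-c_2$ by Bogomolov \cite{Bog77}, it strengthens the inequality $c_1^2\leq 3c_2$. In any dimension, if $K_X$ is ample, one recovers \eqref{eq:MY} by letting $t\to\infty$ (Remark~\ref{rem:MY}). If $\Omega_X$ is nef, \eqref{eq:main} is a sharp bound for its top Segre number; for threefolds, it becomes
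\[
-c_3(X)\leq 2K_X\cdot c_2(X)-\tfrac{11}{16}K_X^3 .
\]

Our second result describes the equality case.

\begin{thm}\label{thm:unif}
Let $(X,D)$ be a log pair with $K_X+D$ big, admitting a log-canonical model $(X^*,D^*)$. Assume that \eqref{eq:twisted} is an equality for some $t$. Then $D^*=0$, and $X^*$ is the Baily--Borel--Mok compactification of $\B^n/\Gamma$ for a lattice $\Gamma$ without complex reflections.

Conversely, if $X\setminus D$ is the smooth locus of $\B^n/\Gamma$ for such a lattice, then \eqref{eq:twisted} is an equality for all $t$.
\end{thm}

In particular, let $X^*$ be any projective variety with log-canonical singularities and ample canonical divisor. It is the log-canonical model of its smooth locus. So $X^*$ is one of the compactifications above \emph{if and only if its smooth locus attains equality in \eqref{eq:main}}.

The existence of the log-canonical model is a hypothesis in Theorem~\ref{thm:unif}. It holds when $D=0$ by \cite{BCHM10}. It would hold in general by the results on minimal models and abundance announced in \cite{OAI26a,OAI26b}, which we do not use. In the projective case, equality also rules out torsion in $\Gamma$.

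\begin{thm}\label{thm:proj}
A projective manifold $X$ of general type and of dimension $n\geq2$ satisfies
\[
\vol(\Omega_X)=\binom{2n}{n}\frac{\vol(K_X)}{(n+1)^n}
\]
if and only if it is birational to $\B^n/\Gamma$ for a torsion-free cocompact lattice $\Gamma$.
\end{thm}

Let us explain the proof. If $X$ is K\"ahler--Einstein, Demailly's weak Morse inequality bounds $\vol(\Omega_X)$ by an integral over $\PP(\Omega_X)$. The Einstein condition fixes the trace of the horizontal curvature, and the arithmetic--geometric mean inequality gives the constant $\binom{2n-1}{n}n^{-n}$. For surfaces, this only yields $c_1^2\leq 4c_2$. The sharp constant comes from a pointwise statement, Proposition~\ref{prop:pointwise}: among all K\"ahler--Einstein curvature tensors, the one of the ball has the largest Morse integral. No sign condition on the bisectional curvature is needed there.

In general we use metrics that are Einstein up to an error which is small in $L^1$ only. Such an error could dominate a Morse integral. We remove its effect by a conformal change supported on a set of small volume, found by solving an obstacle problem. In the equality case, the metrics converge on a Zariski open set to a complex hyperbolic metric, and we conclude by studying its developing map near the boundary.

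\subsection{Comparison with earlier work}

\begin{enumerate}
\item Inequality \eqref{eq:MY} was extended to klt varieties by Greb--Kebekus--Peternell--Taji \cite{GKPT19} and to minimal pairs by Guenancia--Taji \cite{GT22}. Uniformization theorems were obtained in the klt setting in \cite{GKPT19,CGG24}, and for open varieties by Kobayashi \cite{Kob85} and Deng \cite{Deng22}, among others. M\"uller \cite{Mul26} characterizes ball quotients among smooth minimal varieties of general type by their Chern numbers. All these criteria use Chern classes. We do not know of an earlier appearance of \eqref{eq:main}, even for surfaces.

\item The starting point of this work is \cite{Cad24}. Its uniformization theorem assumes equality in \eqref{eq:MY}, isolated singularities, and a resolution whose discrepancies all equal $-1$. Theorem~\ref{thm:unif} needs neither of the last two conditions. Its numerical hypothesis is different, however, so we make no claim on the question of \cite{Cad24} about equality in \eqref{eq:MY} for arbitrary log-canonical singularities. In Section~\ref{sec:unif}, we use the local normal forms of \cite{Cad24} for maps to the ball. The role played there by special varieties is taken here by a lower bound on the K\"ahler--Einstein potential.

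\item Campana and P\u{a}un \cite{CP15} proved that $K_X+D$ is big whenever $\Omega_X(\log D)$ is big. Inequality \eqref{eq:main} is the sharp quantitative form of their theorem, which we invoke when $K_X+D$ is not big.

\item Treating Morse integrals as expectations over the fibers is an idea of Demailly \cite{Dem11}, who used it to get lower bounds for jet differentials. The lower bound in the converse part of Theorem~\ref{thm:unif} follows \cite{Cad21}. Our regularized Monge--Amp\`ere equations and their a priori estimates are adapted from \cite{Tsu88,BG14,Gue16}.
\end{enumerate}

\subsection{Organization of the article}

\begin{enumerate}
\item Section~\ref{sec:notation}: notation, and facts on volumes, curvature and the ball.
\item Section~\ref{sec:pointwise}: the pointwise inequality for curvature tensors.
\item Section~\ref{sec:ineq}: proof of Theorem~\ref{thm:ineq}.
\item Section~\ref{sec:limit}: construction of a complex hyperbolic metric in the equality case.
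\item Section~\ref{sec:unif}: proofs of Theorems~\ref{thm:unif} and~\ref{thm:proj}.
\item Section~\ref{sec:analysis}: two lemmas of analysis, independent of the rest.
\end{enumerate}

\section{Notation and preliminary remarks}\label{sec:notation}

\subsection{Volumes and models}\label{sec:volumes}

Let $\mathcal E$ be a vector bundle of rank $n$ on a projective $n$-fold, and let $L$ be a $\Q$-divisor. We write $\PP(\mathcal E)$ for the bundle of rank one quotients, and $\vol(\mathcal E\langle L\rangle)$ for the volume of $\mathcal O(1)+L$ on $\PP(\mathcal E)$. It measures the growth of $h^0(\Sym^m\mathcal E\otimes\mathcal O(mL))$. Volumes are continuous, and are multiplied by the degree under a generically finite pull-back; see \cite{Laz04} for background.

A \emph{modification} of $(X,D)$ is a log pair $(Y,D_Y)$ with a birational morphism $\mu:Y\to X$ such that $D_Y=\mu^{-1}(D)$ as sets. Logarithmic forms pull back under $\mu$. With Hartogs' theorem, this shows that $v_t$ and the log-canonical volume are unchanged. It also shows that
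\begin{equation}\label{eq:N1}
K_Y+D_Y=\mu^*(K_X+D)+N_1,\qquad N_1\geq0\ \text{ and $\mu$-exceptional}.
\end{equation}

Let $\Delta$ be a $\Q$-divisor with $0\leq\Delta\leq D$ and $K_X+\Delta$ big. If $(X^*,\Delta^*)$ is the log-canonical model of $(X,\Delta)$, then $K_{X^*}+\Delta^*$ is ample. Moreover, every sufficiently high modification has a birational morphism $\pi:Y\to X^*$ that contracts all $\mu$-exceptional divisors, and
\begin{equation}\label{eq:N0}
\mu^*(K_X+\Delta)=P+N_0,\qquad P=\pi^*(K_{X^*}+\Delta^*),
\end{equation}
with $N_0\geq 0$ and $\pi$-exceptional. In particular $P^n=\vol(K_X+\Delta)$. The model exists if $\Delta$ has coefficients $<1$ \cite{BCHM10}.

\subsection{Curvature}\label{sec:curv}

We put $dd^c=\frac{i}{2\pi}\partial\overline\partial$ and $\Ric\omega=-dd^c\log\omega^n$. At a point of a K\"ahler manifold $(Z,\omega)$, we identify real $(1,1)$-forms with hermitian matrices, so that $\omega$ is the identity $I$. We write $\Delta_\omega=\tr dd^c$, and use $|\cdot|$ for the operator norm and $\|\cdot\|$ for the Hilbert--Schmidt norm. For a unit tangent vector $v$, let $\Pi_v$ be the hermitian form $x\mapsto|\langle x,v\rangle|^2$. The symbol $\E$ denotes the average over $v$ in the unit sphere. For a hermitian matrix $A$, we put
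\[
\detp A=\det A\ \text{ if }A\geq0,\qquad \detp A=0\ \text{ otherwise}.
\]
This function is locally Lipschitz. It has compact support in each half-space $\{\tr A\leq a\}$, so it is Lipschitz there.

A \emph{Bochner tensor} is a tensor $B_{i\bar jk\bar l}$ with the symmetries of a K\"ahler curvature tensor, all of whose traces vanish. We write $B_v$ for the hermitian form $B(\cdot,\cdot,v,\bar v)$.

The metric $\omega$ induces a metric on $\mathcal O(1)\to\PP(\Omega_Z)$. Its curvature form at $[v]$ is the direct sum of the Fubini--Study form of the fiber, of volume $1$, and of a horizontal form that we denote by $\frac1{n+1}R_v$. Write $\Ric\omega=-\omega-\beta$. The standard decomposition of the curvature tensor gives
\begin{equation}\label{eq:decomp}
\tr R_v=(n+1)\big(1+\beta(v,\bar v)\big),\qquad R_v=I+\Pi_v+B_v+O(|\beta|).
\end{equation}
Here $B$ is the suitably normalized Bochner tensor of $\omega$, and the implied constant depends only on $n$. If $\beta=0$ and $B=0$, then $\omega$ is locally holomorphically isometric to the K\"ahler--Einstein metric $\omega_\B$ of the ball.

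\subsection{Maps to the ball}\label{sec:ball}

One has $\omega_\B=-(n+1)dd^c\log l$, where $l=1-|z|^2$. The same formula holds in the Siegel model $\{\operatorname{Im}y_n>|y'|^2\}$ attached to a point of $\partial\B^n$, with $l=\operatorname{Im}y_n-|y'|^2$. We call the positive multiples of this second function the \emph{heights} attached to that point. For a height, $d\log l$ has constant norm. If $l$ and $l'$ are heights attached to distinct points, then $ll'$ is bounded. Indeed, one reduces to $l'=l/|y_n|^2$, and then $ll'\leq1$.

We will use the following consequence of the nilpotent orbit theorem.

\begin{prop}[{\cite[Proposition 7.1]{Cad24}}]\label{prop:normal}
Let $W$ be a polydisk centered at $0$, and let $\psi:W\setminus\{z_1\cdots z_r=0\}\to\B^n$ be a multivalued holomorphic map with monodromy in $\PU(n,1)$. Up to an automorphism of $\B^n$, there are holomorphic functions $f_j$ on $W$ and exponents $\alpha_j\in[0,1)^r$ such that one of the following holds.
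\begin{enumerate}
\item $\psi=(z^{\alpha_1}f_1,\dots,z^{\alpha_n}f_n)$, and the limit of $\psi$ at $0$ lies in $\B^n$.
\item In a Siegel model, $\psi=\big(z^{\alpha_1}f_1,\dots,z^{\alpha_{n-1}}f_{n-1},\,f_n+\frac1{2\pi i}\sum_{q\leq r}\tau_q\log z_q\big)$, where the $\tau_q\geq0$ are not all zero.
\end{enumerate}
\end{prop}

Let $l$ be the function $1-|z|^2$ in case (1) and the height in case (2), and put $l_W=l\circ\psi$. This function is single valued. After shrinking $W$, it is bounded below by a positive constant, and
\begin{equation}\label{eq:l}
l_W=-\frac1{2\pi}\sum_q\tau_q\log|z_q|+(\text{a bounded continuous function on }W),
\end{equation}
where all $\tau_q$ are zero in case (1).

\section{An extremal property of the complex hyperbolic curvature tensor}\label{sec:pointwise}

\begin{prop}\label{prop:pointwise}
Let $n\geq2$ and $t\geq0$. There is $c=c(n,t)>0$ such that every Bochner tensor $B$ on $\C^n$ satisfies
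\[
\E\,\detp\big((1+t)I+\Pi_v+B_v\big)\leq(t+2)(t+1)^{n-1}\big(1-c\min(1,\|B\|^2)\big).
\]
\end{prop}

We will apply the next lemma around two different matrices, according to the size of $B$.

\begin{lem}\label{lem:det}
Every hermitian matrix $M$ satisfies
\[
\detp(I+M)\leq\frac{e^{\tr M}}{1+\|M\|^2/3}.
\]
\end{lem}

\begin{proof}
The exponential lies above its Taylor polynomial of degree $5$. So for $m\geq-1$,
\[
e^m-(1+m)\Big(1+\frac{m^2}3\Big)\geq\frac{m^2(m-2)^2}{24}+\frac{m^5}{120}\geq0 .
\]
We may assume $I+M\geq0$. Apply this to the eigenvalues $m_i$ of $M$, and use $\prod(1+m_i^2/3)\geq1+\sum m_i^2/3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pointwise}]
Let $A_0=(1+t)I+\Pi_v$, so that $\det A_0=(t+2)(t+1)^{n-1}$. Put
\[
F=\frac{\detp(A_0+B_v)}{\det A_0},\qquad r=\frac{\|B_v\|}{1+t},\qquad \sigma^2=\E\,r^2,
\]
and let $\kappa=\frac n{n+1}$ and $\nu=(n+2)(n+3)$.

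\step{Step 1. Moments.} The average of $v_{i_1}\cdots v_{i_p}\bar v_{j_1}\cdots\bar v_{j_p}$ is the number of permutations that match the $i$'s with the $j$'s, divided by $n(n+1)\cdots(n+p-1)$. As $B$ is trace-free, we get $\tr B_v=0$, $\E B_v=0$, $\E B_v(v,\bar v)=0$, and
\begin{equation}\label{eq:moments}
\E\|B_v\|^2=\frac{\|B\|^2}{n(n+1)},\qquad \E\,B_v(v,\bar v)^2=\frac4\nu\,\E\|B_v\|^2 .
\end{equation}
It thus suffices to prove that $\E F\leq 1-c\min(1,\sigma^2)$ for some $c=c(n)>0$.

\step{Step 2. Expansion around $A_0$.} Let $M=A_0^{-1/2}B_vA_0^{-1/2}$ and $x=\tr M$, so that $F=\detp(I+M)$. Let $(b_{ij})$ be the matrix of $B_v/(1+t)$ in a unitary basis starting with $v$, and let $\lambda=\frac{1+t}{2+t}\in[\frac12,1)$. For $i,j\geq2$,
\[
M_{11}=\lambda b_{11},\qquad M_{1j}=\sqrt\lambda\,b_{1j},\qquad M_{ij}=b_{ij},\qquad x=-(1-\lambda)b_{11}.
\]
Since $\lambda\geq\frac12$ and $\lambda^2+(1-\lambda)^2\geq\frac12$, we find with \eqref{eq:moments} that
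\[
\|M\|^2+x^2\geq\frac{r^2}2,\qquad \E x=0,\qquad \E x^2\leq\frac{\sigma^2}\nu .
\]
We claim that for every $v$,
\begin{equation}\label{eq:majorant}
F+\frac34\,\frac{r^2}{6+r^2}\leq1+x+x^2 .
\end{equation}
If $F=0$, this holds because $1+x+x^2\geq\frac34$. Otherwise $M_{11}>-1$, so $x\leq1$, and therefore $e^x\leq1+x+\frac34x^2$. Put $\ell=\|M\|^2/(3+\|M\|^2)\in[0,1)$. Lemma~\ref{lem:det} gives $F\leq e^x(1-\ell)$, while
\[
\frac{r^2}{6+r^2}\leq\frac{\|M\|^2+x^2}{3+\|M\|^2+x^2}\leq\ell+\frac{x^2}{3}(1-\ell).
\]
So the left side of \eqref{eq:majorant} is at most $(1-\ell)(e^x+\frac14x^2)+\frac34\ell$. This is a convex combination of two numbers that are at most $1+x+x^2$, which proves the claim.

Averaging \eqref{eq:majorant} and applying Lemma~\ref{lem:moment} to $B_v/(1+t)$, we obtain
\begin{equation}\label{eq:small}
\E F\leq1+\frac{\sigma^2}\nu-\frac{3\sigma^2}{\pi^2\kappa\,(6+\sigma^2)} .
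\end{equation}

\step{Step 3. Expansion around a scalar matrix.} Let $a=1+t+\frac1n$. Then $A_0+B_v=a(I+M')$, where $M'=(\Pi_v-\frac1nI+B_v)/a$ has trace zero and mean zero. Since $\E B_v(v,\bar v)=0$, we have
\[
\E\|M'\|^2\geq a^{-2}\,\E\|B_v\|^2\geq\kappa^2\sigma^2 .
\]
With $y=\frac1{1+t}\leq1$, we have $a^n/\det A_0=(1+\frac yn)^n/(1+y)$. This is increasing in $y$, so it is at most $\frac12(1+\frac1n)^n$. Lemmas~\ref{lem:det} and~\ref{lem:moment}, together with $4/\pi^2>2/5$, now give
\begin{equation}\label{eq:large}
\E F\leq\frac12\Big(1+\frac1n\Big)^n\Big(1-\frac25\,\frac{\kappa\sigma^2}{3+\kappa^2\sigma^2}\Big).
\end{equation}

\step{Step 4. The two estimates cover all cases.} Let $\sigma_0^2=3$ if $n=2$, and $\sigma_0^2=6$ if $n\geq3$.

Assume first that $\sigma\leq\sigma_0$. One has $\kappa(6+\sigma_0^2)\leq\frac{3\nu}{10}$: this is an equality for $n=2,3$, and for $n\geq4$ the left side is less than $12$ while $\nu\geq42$. So \eqref{eq:small} gives
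\[
\E F\leq1-\Big(\frac{10}{\pi^2}-1\Big)\frac{\sigma^2}{\nu},
\]
which suffices since $\pi^2<10$.

Assume now that $\sigma\geq\sigma_0$. The right side of \eqref{eq:large} decreases with $\sigma$, so we evaluate it at $\sigma_0$. For $n=2$, we get $\frac98\cdot\frac{53}{65}<1$. For $n\geq3$, we have $\frac{4\kappa}{5(1+2\kappa^2)}\geq\frac4{15}$ because $\frac12\leq\kappa\leq1$, so we get at most $\frac{11e}{30}<1$.
\end{proof}

\section{The birational Miyaoka--Yau inequality}\label{sec:ineq}

In Sections~\ref{sec:morse} and~\ref{sec:metrics}, we fix a log pair $(Y,D_Y)$ and $t\in\Q_{\geq0}$. For $k\geq1$, let $Y_k$ be the orbifold with underlying space $Y$ and ramification of order $k$ along each component $D_i$ of $D_Y$. Its charts are given by $z_i=w_i^k$ for the coordinates $z_i$ defining $D_Y$, and its canonical divisor is $K_{Y_k}=K_Y+(1-\frac1k)D_Y$. We put
\[
v_{t,k}=\vol\Big(\Omega_Y(\log D_Y)\big\langle\tfrac t{n+1}K_{Y_k}-\tfrac1kD_Y\big\rangle\Big).
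\]
By continuity of the volume, $v_{t,k}\to v_t(Y,D_Y)$ as $k\to\infty$.

\subsection{Morse integrals of almost Einstein metrics}\label{sec:morse}

\begin{prop}\label{prop:morse}
There are $c,C>0$, depending only on $n$ and $t$, with the following property. Let $\omega$ be a K\"ahler metric on $Y_k$ with Bochner tensor $B$, and write $\Ric\omega=-\omega-\beta$. If $0<\varepsilon\leq1$ and $\int|\beta|\,\omega^n<\varepsilon^2\int\omega^n$, then
\[
v_{t,k}\leq b(t)\int_Y\big(1+C\varepsilon-c\min(1,\|B\|^2)\big)\,\omega^n .
\]
\end{prop}

\begin{proof}
Let $a=n+1+nt$. For a real function $G$ on $Y_k$, put
\[
A_v=R_v+t(I+\beta)+a\,dd^cG .
\]

\step{Step 1. The Morse inequality.} We claim that for all $G\in W^{2,n}(Y_k)$,
\begin{equation}\label{eq:morse}
v_{t,k}\leq\binom{2n-1}{n}\frac1{(n+1)^n}\int_Y\E\big(\detp A_v\big)\,\omega^n .
\end{equation}
The right side is continuous in $G\in W^{2,n}$, so we may assume that $G$ is smooth. By Kawamata's covering lemma \cite[Proposition 4.1.12]{Laz04}, there is a finite map $p:Y'\to Y$ from a projective manifold with $p^*D_i=kD_i'$ for all $i$. Locally, $p$ lifts to the charts of $Y_k$. The cotangent bundle of $Y_k$ pulls back to the locally free subsheaf $\mathcal E\subset p^*\Omega_Y(\log D_Y)$ generated by the $w_i\,dz_i/z_i$ and the remaining $dz_j$. It contains $p^*\Omega_Y(\log D_Y)(-\sum D_i')$, so
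\[
(\deg p)\,v_{t,k}\leq\vol\big(\mathcal E\langle\tfrac t{n+1}p^*K_{Y_k}\rangle\big).
\]
The metric $\omega$ induces a smooth metric on $\mathcal O(1)+\frac t{n+1}p^*K_{Y_k}$ over $\PP(\mathcal E)$. Add $\frac a{n+1}G$ to its weight, and let $\Theta$ be the resulting curvature form. Over a dense open subset of $Y'$, it is the direct sum of the Fubini--Study form and of the horizontal form $\frac1{n+1}A_v$. Demailly's weak Morse inequality \cite{Dem85} bounds the volume by $\int_{\{\Theta>0\}}\Theta^{2n-1}$. This integral is $\deg p$ times the right side of \eqref{eq:morse}.

\step{Step 2. Choice of $G$.} Pick a smooth function $f\geq|\beta|$ with mean value $<\varepsilon^2$. Lemma~\ref{lem:obstacle} provides $G\geq0$ such that $f+\Delta_\omega G\leq\varepsilon$ and
\[
\int_{\{G>0\}}\omega^n\leq\varepsilon\int_Y\omega^n .
\]
By \eqref{eq:decomp}, we have almost everywhere, for all $v$,
\[
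\tr A_v\leq a\,(1+|\beta|+\Delta_\omega G)\leq2a,\qquad\text{hence}\qquad\detp A_v\leq(2a/n)^n .
\]
So the set $\{G>0\}$ contributes at most $C\varepsilon\int\omega^n$ to \eqref{eq:morse}.

Almost everywhere on $\{G=0\}$, the second derivatives of $G$ vanish. There we have $|\beta|\leq f\leq\varepsilon$, and \eqref{eq:decomp} gives $A_v=(1+t)I+\Pi_v+B_v+O(\varepsilon)$. As $\detp$ is Lipschitz on $\{\tr\leq2a\}$, Proposition~\ref{prop:pointwise} yields
\[
\E\,\detp A_v\leq(t+2)(t+1)^{n-1}\big(1-c\min(1,\|B\|^2)\big)+C\varepsilon .
\]
We add the two contributions. The term $\min(1,\|B\|^2)$ can be integrated over all of $Y$ at the cost of enlarging $C$.
\end{proof}

\subsection{Construction of almost Einstein metrics}\label{sec:metrics}

Assume that
\[
K_Y+D_Y=P+N,
\]
where $P$ is a big and semi-ample $\Q$-divisor and $N$ is effective. We make the following choices.
\begin{enumerate}
\item A smooth semi-positive form $\theta_P\in c_1(P)$.
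\item An integer $q\geq1$ with $qN$ integral, and a section $s_N$ defining $qN$. We endow $\mathcal O(qN)$ with a metric of curvature $q\theta_N$ such that $|s_N|\leq1$.
\item Sections $s_i$ defining the $D_i$, with metrics such that $|s_i|\leq e^{-1}$. We put $s_D=\prod s_i$, and let $\theta_D$ be the curvature of $\mathcal O(D_Y)$.
\item A smooth volume form $dV$ with $dd^c\log dV=\theta_P+\theta_N-\theta_D$.
\item A K\"ahler form $\omega_0$ on $Y$ such that $\omega_0-\theta_D$ is K\"ahler.
\end{enumerate}
For $k\geq1$ and $0<\delta<1$, put
\[
\theta_k=\theta_P+\tfrac1k(\omega_0-\theta_D),\qquad g_\delta=\tfrac1q\log(|s_N|^2+\delta).
\]
Adding to the K\"ahler form $\theta_k$ a small multiple of $dd^c\sum|s_i|^{2/k}$ gives a K\"ahler metric on $Y_k$, and $|s_D|^{-2+2/k}dV$ is a smooth volume form on $Y_k$. By the Aubin--Yau theorem \cite{Yau78}, which holds on orbifolds with the same proof (see e.g.\ \cite{Kob85}), there is a K\"ahler metric $\omega=\theta_k+dd^c\varphi$ on $Y_k$ with
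\begin{equation}\label{eq:MA}
\omega^n=e^{\varphi+g_\delta}\,|s_D|^{-2+2/k}\,dV .
\end{equation}
It satisfies $\Ric\omega=-\omega-\beta$, where
\begin{equation}\label{eq:beta}
\beta=\theta_N+dd^cg_\delta-\tfrac1k\omega_0 .
\end{equation}
The integral $\int e^\varphi|s_N|^{2/q}dV$ is at most $\int\theta_k^n$. Jensen's inequality then bounds $\int\varphi\,dV$ from above. Since $\varphi$ is $\theta_1$-plurisubharmonic, it follows that
\begin{equation}\label{eq:upper}
\varphi\leq C,\qquad\text{with $C$ independent of $k$ and $\delta$.}
\end{equation}

\begin{lem}\label{lem:metrics}
One can choose $\delta=\delta_k\to0$ so that the corresponding metrics $\omega_k=\theta_k+dd^c\varphi_k$ satisfy
\[
\lim_{k\to\infty}\int_Y\omega_k^n=P^n,\qquad\limsup_{k\to\infty}\int_Y|\beta_k|\,\omega_k^n\leq n\,N\cdot P^{n-1}.
\]
\end{lem}

\begin{proof}
The first limit is clear. A direct computation gives
\[
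\theta_N+dd^cg_\delta\geq\frac\delta{|s_N|^2+\delta}\,\theta_N\geq-\gamma_\delta,\qquad\text{where }\gamma_\delta=\frac{C_0\,\delta}{|s_N|^2+\delta}\,\omega_0
\]
and $C_0$ is a fixed constant. Hence $|\beta|\leq\tr(\theta_N+dd^cg_\delta+2\gamma_\delta+\frac1k\omega_0)$, and
\[
\int|\beta|\,\omega^n\leq n\int\big(\theta_N+\tfrac1k\omega_0\big)\wedge\theta_k^{n-1}+2n\int\gamma_\delta\wedge\omega^{n-1}.
\]
It suffices to show that the last integral tends to $0$ with $\delta$, for fixed $k$.

By \eqref{eq:upper}, the density in \eqref{eq:MA} is bounded in $L^p(dV)$ for some $p>1$, uniformly in $\delta$. Ko{\l}odziej's theorem \cite{Kol98} then bounds the oscillation of $\varphi$. By the Chern--Levine--Nirenberg inequality \cite{GZ17}, the integral $\int(-\log|s_N|^2)\,\omega_0\wedge\omega^{n-1}$ is bounded uniformly in $\delta$. Finally, comparing $|s_N|^2$ with $\sqrt\delta$ shows that
\[
\frac\delta{|s_N|^2+\delta}\leq\sqrt\delta+\frac{2\log|s_N|^2}{\log\delta},
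\]
which gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ineq}}

If $K_X+D$ is not big, then $\Omega_X(\log D)$ is not big by \cite{CP15}, and both sides of \eqref{eq:main} vanish. So assume that $K_X+D$ is big, and let us prove \eqref{eq:twisted}. Fix an ample divisor $H$ on $X$ such that $H-D$ and $H-(K_X+D)$ are linearly equivalent to effective divisors.

For $j\gg0$, the divisor $L_j=K_X+(1-\frac1j)D$ is big, and $(X,(1-\frac1j)D)$ has a log-canonical model. Take a modification $(Y,D_Y)$ dominating it. By \eqref{eq:N1} and \eqref{eq:N0},
\[
K_Y+D_Y=P+N,\qquad N=N_0+N_1+\tfrac1j\mu^*D,\qquad P^n=\vol(L_j).
\]
The divisors $N_0$ and $N_1$ are $\pi$-exceptional, so $(N_0+N_1)\cdot P^{n-1}=0$. The divisors $P$ and $\mu^*H$ are nef, and $\mu^*H-P$ is pseudo-effective. Thus
\[
N\cdot P^{n-1}=\tfrac1j\,\mu^*D\cdot P^{n-1}\leq\tfrac1j\,\mu^*H\cdot P^{n-1}\leq\tfrac1jH^n .
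\]
Define $\varepsilon_j>0$ by $\varepsilon_j^2=2nH^n/(j\vol(L_j))$; it tends to $0$ as $j\to\infty$. By Lemma~\ref{lem:metrics}, Proposition~\ref{prop:morse} applies to $\omega_k$ with $\varepsilon=\varepsilon_j$ when $k$ is large. Letting $k\to\infty$, we get
\[
v_t(X,D)=v_t(Y,D_Y)\leq b(t)\,(1+C\varepsilon_j)\vol(L_j).
\]
The constant $C$ depends only on $n$ and $t$, so we may let $j\to\infty$. \qed

\begin{rem}\label{rem:MY}
Assume that $D=0$ and that $K_X$ is ample, and put $h=K_X/(n+1)$. For $t\gg0$, the class $\mathcal O(1)+th$ is ample, and \eqref{eq:twisted} reads
\[
\sum_{j=0}^n\binom{2n-1}{n-j}\,t^{n-j}\left(s_j\cdot h^{n-j}-\binom{n+j}{j}h^n\right)\leq0 .
\]
Here $s_0=1$, $s_1=K_X$, $s_2=c_1^2-c_2,\dots$ are the Segre classes of $\Omega_X$. The terms $j=0$ and $j=1$ vanish. So the coefficient of $t^{n-2}$ is non-positive, and this is exactly \eqref{eq:MY}.
\end{rem}

\section{The equality case: construction of a complex hyperbolic metric}\label{sec:limit}

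We now make the assumptions of the first part of Theorem~\ref{thm:unif}. Choose a modification $(Y,D_Y)$ with a morphism $\pi:Y\to X^*$, such that $\Sigma=D_Y\cup\Exc(\pi)$ is a simple normal crossing divisor. Let $U=Y\setminus\Sigma$, and let $s_\Sigma$ be a section defining $\Sigma$, with $|s_\Sigma|\leq\frac12$. By \eqref{eq:N1} and \eqref{eq:N0},
\[
K_Y+D_Y=P+N,\qquad P=\pi^*(K_{X^*}+D^*),
\]
where $N\geq0$ is $\pi$-exceptional. In particular $N\cdot P^{n-1}=0$. We use the notation of Section~\ref{sec:metrics}, taking for $\theta_P$ the pull-back of a multiple of a Fubini--Study form on $X^*$.

\begin{prop}\label{prop:limit}
There is a K\"ahler metric $\omega=\theta_P+dd^c\varphi$ on $U$, of finite volume and locally isometric to $\omega_\B$, such that
\begin{equation}\label{eq:limitMA}
\omega^n=e^{\varphi}\,|s_N|^{2/q}\,|s_D|^{-2}\,dV
\end{equation}
and such that, for every $\varepsilon>0$,
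\begin{equation}\label{eq:lelong}
\varepsilon\log|s_\Sigma|-C_\varepsilon\leq\varphi\leq C .
\end{equation}
\end{prop}

\begin{proof}
We will extract a limit from the metrics $\omega_k$ of Lemma~\ref{lem:metrics}. All constants below are independent of $k$.

\step{Step 1. A barrier.} Let $\vartheta=-\sum_i\log(-\log|s_i|^2)$. Fix an ample divisor $A$ on $Y$. For $m$ large and divisible, a basis $(\sigma_\alpha)$ of $H^0(Y,mP-A)$ has no common zero outside $\Exc(\pi)$. With suitable metrics, and for small $\eta>0$, the function
\[
\chi=\tfrac1m\log\sum|\sigma_\alpha|^2+\eta\log|s_\Sigma|^2+\eta\,\vartheta-C
\]
is smooth on $U$ and satisfies there
\begin{gather*}
C\log|s_\Sigma|\leq\chi\leq c\log|s_\Sigma|,\\
\theta_P+dd^c\chi\geq c\,\omega_0,\qquad(\theta_P+dd^c\chi)^n\geq c\,e^{2\vartheta}|s_D|^{-2}dV .
\end{gather*}
The last inequality is the usual estimate for a metric of Poincar\'e type along $D_Y$.

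\step{Step 2. Lower bound on the potentials.} Let $0<\varepsilon\leq1$. The function $\varphi_k-\varepsilon\chi$ attains its minimum on $U$. At that point $\omega_k\geq\varepsilon(\theta_P+dd^c\chi)$, so \eqref{eq:MA} gives $\varphi_k\geq2\vartheta-C_\varepsilon$ there. Since $2\vartheta-\varepsilon\chi$ is bounded below on $U$, we get
\begin{equation}\label{eq:lower}
\varphi_k\geq\varepsilon\chi-C_\varepsilon\quad\text{on }U .
\end{equation}

\step{Step 3. Second order estimate.} Let $\lambda$ be the trace of $\omega_0$ with respect to $\omega_k$; for each $k$, it is bounded on $U$. Write $g=g_{\delta_k}$ and $\Delta=\Delta_{\omega_k}$. For $C$ large, the form $dd^cg+C\omega_0$ is semi-positive and dominates $\beta_k$, by \eqref{eq:beta}. The Chern--Lu inequality for the identity map $(U,\omega_k)\to(Y,\omega_0)$ therefore gives
\[
\Delta\log\lambda\geq-1-\Delta g-C\lambda .
\]
We also have $\Delta(\chi-\varphi_k)\geq c\lambda-n$. So for a large constant $a$, the function $w=\log\lambda+g+a(\chi-\varphi_k)$ satisfies $\Delta w\geq\lambda-C$. It attains its maximum on $U$, and $\lambda\leq C$ at that point. By \eqref{eq:lower} with $\varepsilon=1$, it follows that $w\leq C$ on $U$.

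On a compact subset of $U$, this bounds $\lambda$, because of \eqref{eq:upper}. With \eqref{eq:MA}, we deduce that the $\omega_k$ are uniformly equivalent to $\omega_0$ there. By the complex Evans--Krylov estimate (see \cite{GZ17}) and Schauder theory, a subsequence of $(\varphi_k)$ converges in $\mathcal C^\infty_{\rm loc}(U)$. Its limit $\varphi$ defines a K\"ahler metric $\omega$ that satisfies \eqref{eq:limitMA} and \eqref{eq:lelong}, with $\Ric\omega=-\omega$ and $\int_U\omega^n\leq P^n$.

\step{Step 4. The Bochner tensor vanishes.} Since $N\cdot P^{n-1}=0$, Proposition~\ref{prop:morse} applies to $\omega_k$ with $\varepsilon=\varepsilon_k\to0$. If $B_k$ is the Bochner tensor of $\omega_k$, we obtain
\[
v_t(X,D)\leq b(t)\Big(P^n-c\limsup_{k\to\infty}\int_Y\min(1,\|B_k\|^2)\,\omega_k^n\Big).
\]
By hypothesis, $v_t(X,D)=b(t)P^n$. So the integrals tend to $0$, and the Bochner tensor of $\omega$ vanishes on $U$.
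\end{proof}

\section{Uniformization}\label{sec:unif}

\subsection{From equality to a ball quotient}

We keep the notation of Section~\ref{sec:limit}, and prove the first part of Theorem~\ref{thm:unif}. Let $\psi:U\to\B^n$ be the developing map of $\omega$. It is multivalued and \'etale, has monodromy in $\PU(n,1)$, and satisfies $\psi^*\omega_\B=\omega$.

\step{Step 1. The potential near the boundary.} Let $W$ be a small polydisk adapted to $\Sigma$ and centered at a point of $\Sigma$. Write $\theta_P=dd^c\rho$ on $W$, and let $l_W$ be as in \eqref{eq:l}. The function
\begin{equation}\label{eq:h}
h_W=\rho+\varphi+(n+1)\log l_W
\end{equation}
is pluriharmonic on $W\setminus\Sigma$. By \eqref{eq:l} and \eqref{eq:lelong}, we have $|h_W|\leq-\varepsilon\log|s_\Sigma|+C_\varepsilon$ for every $\varepsilon>0$. Hence $h_W$ extends pluriharmonically to $W$.

It follows that $\varphi$ extends to a continuous function $Y\to[-\infty,+\infty)$. The set $\Sigma_\infty=\{\varphi=-\infty\}$ is a union of components of $\Sigma$: in $W$, it consists of those with $\tau_q>0$. As $\varphi$ is $\theta_P$-plurisubharmonic, it is constant on the fibers of $\pi$, which are compact and connected. So $\Sigma_\infty=\pi^{-1}(S)$ for a closed subvariety $S\subset X^*$.

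\step{Step 2. The set $S$ is finite.} Let $E$ be a component of $\Sigma_\infty$. Every polydisk $W$ centered on $E$ is in case (2) of Proposition~\ref{prop:normal}. We multiply $l_W$ by a constant so that $l_W/(-\log|s_\Sigma|)\to1$ at the general points of $E\cap W$.

Let $y\in E$ belong to two such polydisks $W$ and $W'$. Near $y$, the functions $l_W$ and $l_{W'}$ are obtained by composing one branch of $\psi$ with two heights. Both tend to $+\infty$ at $y$. By Section~\ref{sec:ball}, the two heights are attached to the same point, so $l_W/l_{W'}$ is constant near $y$. Our normalization makes this constant equal to $1$.

The $l_W$ thus define a single function $l_E$ on the complement of $\Sigma$ in a neighborhood of $E$. By \eqref{eq:h}, the function $u_E=\varphi+(n+1)\log l_E$ extends smoothly to this neighborhood, and $dd^cu_E=-\theta_P$. So $P$ is numerically trivial on $E$, and $\pi(E)$ is a point.

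\step{Step 3. A height near each point of $S$.} Let $x\in S$, and write $\theta_P=dd^c\rho$ near $\pi^{-1}(x)$. For each component $E$ of $\pi^{-1}(x)$, the pluriharmonic function $\rho+u_E$ is constant on $E$. We rescale $l_E$ so that this constant is zero. Near a point of $E\cap E'$, the functions $l_E$ and $l_{E'}$ are constant multiples of the same $l_W$. So $u_E-u_{E'}$ is constant near that point, where it vanishes.

The $l_E$ therefore glue to a function $l_x$, defined on the complement of $\Sigma$ in a neighborhood of $\pi^{-1}(x)$. The function $\log l_x$ tends to $+\infty$ along $\pi^{-1}(x)$, and its differential has constant norm for $\omega$.

\step{Step 4. The variety $X^\circ=X^*\setminus S$ is klt, and $D^*=0$.} Near a general point of a component of $\Sigma$ outside $\Sigma_\infty$, the function $\varphi$ is bounded. Since $\omega$ has finite volume, \eqref{eq:limitMA} shows that the coefficient of $N-D_Y$ along this component is $>-1$.

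A component of $D_Y$ that is not $\pi$-exceptional has coefficient $-1$. It would then lie in $\Sigma_\infty$, against Step 2. So $D^*=0$, and $X^*\setminus\pi(U)$ has codimension at least $2$. The formula $K_Y=\pi^*K_{X^*}+N-D_Y$ now shows that $X^\circ$ is klt. From here on we identify $U$ with $\pi(U)$.

\step{Step 5. Orbifold charts.} This step is a local version of an argument of \cite{GKPT19}. By Braun's theorem \cite{Bra21}, each point of the klt variety $X^\circ$ has a small neighborhood $V$ whose smooth locus has finite fundamental group. This group is also $\pi_1(V\cap U)$. The universal cover of $V\cap U$ extends to a finite Galois cover $V'\to V$, \'etale in codimension one. The normal space $V'$ is klt, so it has rational singularities.

On $V'$, the map $\psi$ is single valued outside a subset of codimension at least $2$. It extends to $V'$ by normality, and takes values in $\B^n$ by the maximum principle. Its differential trivializes the tangent sheaf of $V'$. A space with rational singularities and locally free tangent sheaf is smooth \cite{KS21}, so $V'$ is smooth. The Jacobian of $\psi$ vanishes on no divisor, so $\psi$ is \'etale on $V'$. Thus $X^\circ$ is an orbifold modelled on $(\PU(n,1),\B^n)$, whose isotropy groups contain no complex reflection.

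\step{Step 6. Conclusion.} For $x\in S$, the function $\log l_x$ extends to a punctured neighborhood of $x$ in $X^\circ$, with a uniform local Lipschitz constant, and tends to $+\infty$ at $x$. So every path in $X^\circ$ that tends to a point of $S$ has infinite length. As $X^*$ is compact, the orbifold $X^\circ$ is complete.

A complete Riemannian orbifold of non-positive curvature is developable \cite[Chapter III.$\mathcal G$]{BH99}. Hence $X^\circ=\B^n/\Gamma$ for a discrete group $\Gamma$ without complex reflections. It is a lattice because the volume is finite. Finally, $X^*$ and the Baily--Borel--Mok compactification are both normal, and both add one point to each end of $X^\circ$. They are therefore isomorphic. \qed

\subsection{Ball quotients attain equality}

Let $\Gamma$ be a lattice without complex reflections, let $X^*$ be the compactification of $\B^n/\Gamma$, and let $U$ be the smooth locus of $\B^n/\Gamma$. The metric $\omega_\B$ descends to a K\"ahler metric $\omega$ on $U$. We may take for $X$ a log resolution of $X^*$ that is an isomorphism over $U$, with $D=X\setminus U$. As $X^*$ is log-canonical, $K_X+D$ is the pull-back of $K_{X^*}$ plus an effective exceptional divisor. So
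\[
\vol(K_X+D)=K_{X^*}^n=\int_U\omega^n,
\]
where the last equality follows from \cite{Mum77,Mok12} after passing to a neat subgroup of finite index.

The metric $\omega$ induces over $U$ a metric on $\mathcal O(1)+\frac t{n+1}(K_X+D)$. Its curvature form $\Theta$ is positive, with horizontal part $\frac1{n+1}((1+t)I+\Pi_v)$. By the Ahlfors--Schwarz lemma, the local sections of $T_X(-\log D)$ have locally bounded norm. So the local weights of this metric are bounded above, and extend as plurisubharmonic functions to $\PP(\Omega_X(\log D))$; see \cite{Cad21}. By Boucksom's theorem \cite{Bou02}, the volume is at least the integral of the top power of the absolutely continuous part of the curvature current. Thus
\[
v_t(X,D)\geq\int_{\PP(\Omega_U)}\Theta^{2n-1}=b(t)\int_U\omega^n=b(t)\vol(K_X+D).
\]
Theorem~\ref{thm:ineq} gives the opposite inequality. This ends the proof of Theorem~\ref{thm:unif}. \qed

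\subsection{The projective case}

Let us prove Theorem~\ref{thm:proj}. Both volumes are birational invariants, so the condition is sufficient by Theorem~\ref{thm:unif}.

Conversely, assume that $X$ attains equality. We apply the first part of Theorem~\ref{thm:unif} with $D=0$. The canonical model $X^*$ is klt, whereas cusps are not, so the lattice is cocompact. By Selberg's lemma, $X^*=M/\mathsf G$, where $M$ is a compact quotient of $\B^n$ by a torsion-free lattice, and $\mathsf G$ is a finite group acting freely in codimension one. We have $K_M^n=|\mathsf G|\vol(K_X)$, so our hypothesis becomes
\begin{equation}\label{eq:fullvol}
|\mathsf G|\vol(\Omega_X)=\vol(\Omega_M).
\end{equation}
We must show that $\mathsf G$ acts freely.

Suppose that some $g\in\mathsf G$ of prime order $p$ fixes a point of $M$. Choose algebraic local parameters at this point, and a primitive $p$-th root of unity $\zeta$, such that $g^*x_1=\zeta x_1$ and $g^*x_j=\zeta^{a_j}x_j$, with $a_j\geq1$ for $j\geq2$. The blow-up with weights $(1,a_2,\dots,a_n)$ has a chart with coordinates $u=x_1$ and $y_j=x_j/x_1^{a_j}$. There $g$ acts by $(u,y)\mapsto(\zeta u,y)$. Let $Z$ be a projective manifold that dominates this blow-up birationally and admits a morphism $f:Z\to X$ inducing the quotient by $\mathsf G$. Consider
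\[
V_m=H^0(Z,\Sym^mf^*\Omega_X)\subset H^0(Z,\Sym^m\Omega_Z)=H^0(M,\Sym^m\Omega_M).
\]
By \eqref{eq:fullvol}, the series $V_\bullet$ has volume $\vol(\Omega_M)$.

Near a general point of $\{u=0\}$, the map $f$ is a holomorphic function of $(u^p,y)$. For $e=(e_2,\dots,e_n)\in\C^{n-1}$, let
\[
\xi=\frac\partial{\partial u}+u\sum_{j\geq2}e_j\frac\partial{\partial y_j}.
\]
Then $df(\xi)=O(u)$, so $s(\xi)=O(u^m)$ for all $s\in V_m$. On the other hand, the image of $\xi$ in $T_M$ does not vanish, because $dx_1(\xi)=1$. The functions $(u,y,e)$ are coordinates on a birational model of $\PP(\Omega_M)$. The equation $u=0$ thus defines a prime divisor $R$ over $\PP(\Omega_M)$, and every $s\in V_m$, seen as a section of $\mathcal O(m)$, vanishes to order at least $m$ along $R$.

The line bundle $\mathcal O(1)$ is ample on $\PP(\Omega_M)$, since its curvature is positive. Subtracting a non-zero effective divisor from a big and nef divisor strictly decreases the volume \cite[Theorem A]{FKL16}. So $V_\bullet$ has volume less than $\vol(\Omega_M)$, a contradiction. \qed

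\section{Results from analysis}\label{sec:analysis}

\subsection{A moment inequality on the sphere}

The next proof uses the Fourier formula for the first absolute moment, as is classical for Khintchine inequalities.

\begin{lem}\label{lem:moment}
Let $Z$ be a map from the unit sphere of $\C^n$ to a euclidean space, whose coordinates are hermitian forms with mean zero. Let $r=\|Z\|$ and $\sigma^2=\E r^2$. Then for all $a>0$,
\[
\E\,\frac{r^2}{a+r^2}\geq\frac4{\pi^2}\cdot\frac{n+1}n\cdot\frac{\sigma^2}{a+\sigma^2}.
\]
\end{lem}

\begin{proof}
Let $\xi$ be a coordinate of $Z$. In a suitable unitary basis, $\xi=\sum m_i|v_i|^2$ with $\sum m_i=0$. Put $\tau^2=\sum m_i^2$. Let $w$ be a standard complex Gaussian vector, and let $T=\sum m_i|w_i|^2$. The $|w_i|^2$ are independent exponential variables of mean $1$. So $\E T^2=\tau^2$, and
\[
|\E e^{iyT}|=\prod_i(1+m_i^2y^2)^{-1/2}\leq(1+\tau^2y^2)^{-1/2}.
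\]
It follows that
\[
\E|T|=\frac2\pi\int_0^\infty\frac{1-\E\cos(yT)}{y^2}\,dy\geq\frac2\pi\int_0^\infty\frac{1-(1+\tau^2y^2)^{-1/2}}{y^2}\,dy=\frac{2\tau}\pi .
\]
Now $T=|w|^2\,\xi(w/|w|)$, and the two factors are independent. Hence $\E|T|=n\,\E|\xi|$ and $\E T^2=n(n+1)\,\E\xi^2$. This proves that $(\E|\xi|)^2\geq\frac4{\pi^2}\frac{n+1}n\E\xi^2$.

By convexity of the norm, $(\E r)^2$ is at least the sum of the $(\E|\xi|)^2$ over an orthonormal system of coordinates. So $(\E r)^2\geq\frac4{\pi^2}\frac{n+1}n\sigma^2$. We conclude with the Cauchy--Schwarz inequality
\[
(\E r)^2\leq(a+\sigma^2)\,\E\frac{r^2}{a+r^2}.\qedhere
\]
\end{proof}

\subsection{An obstacle problem}

The following is a form of the classical partial balayage.

\begin{lem}\label{lem:obstacle}
Let $(Z,\omega)$ be a compact connected K\"ahler orbifold, and let $f\geq0$ be a smooth function with mean value $\bar f<\varepsilon$. There is a function $G\geq0$, in $W^{2,p}$ for all $p<\infty$, such that
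\[
f+\Delta_\omega G\leq\varepsilon\quad\text{almost everywhere},\qquad\int_{\{G>0\}}\omega^n\leq\frac{\bar f}\varepsilon\int_Z\omega^n .
\]
\end{lem}

\begin{proof}
For $j\geq1$, consider the equation
\[
f+\Delta_\omega G_j=\varepsilon\,(1-e^{-jG_j}).
\]
The function $0$ is a subsolution. Let $w$ solve $\Delta_\omega w=\bar f-f$. After adding a large constant to $w$, it is a positive supersolution for all $j$. So there is a smooth solution with $0\leq G_j\leq w$, and it satisfies $0\leq f+\Delta_\omega G_j\leq\varepsilon$.

By elliptic regularity, a subsequence converges uniformly, and weakly in every $W^{2,p}$, to a function $G\geq0$. We have $0\leq f+\Delta_\omega G\leq\varepsilon$, with equality on the right over $\{G>0\}$. Therefore
\[
\varepsilon\int_{\{G>0\}}\omega^n\leq\int_Z(f+\Delta_\omega G)\,\omega^n=\bar f\int_Z\omega^n .\qedhere
\]
\end{proof}

\end{document}
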